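# Elliptic closed orbits of Reeb pseudo-rotations beyond the first two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a dynamically convex Reeb flow with finitely many prime closed orbits on a star-shaped hypersurface in $\mathbb R^{2n}$. It is known to have two irrationally elliptic closed orbits. We prove that in $\mathbb R^6$ it has three elliptic prime orbits, with no non-degeneracy assumption. For non-degenerate flows we prove three further results. In $\mathbb R^6$ every closed orbit is irrationally elliptic. For every $n\ge4$ there are at least four elliptic prime orbits. In $\mathbb R^8$ there are exactly four prime orbits. The main tool is a one-sided crossing energy estimate for orbits that need not be isolated invariant sets.

## 1. Introduction

Let $\Sigma$ be the smooth boundary of a star-shaped domain $W\subset\mathbb R^{2n}$, $n\ge2$, with its standard contact form $\alpha$. The *multipliers* of a closed Reeb orbit are the eigenvalues of its linearized return map. The orbit is *elliptic* if they all lie on the unit circle. It is *irrationally elliptic* if this map is a symplectic direct sum of irrational rotations.

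The flow is *non-degenerate* if no multiplier of any orbit is a root of unity. It is *dynamically convex* if every closed orbit has lower Conley–Zehnder index at least $n+1$, as is the case when $W$ is strictly convex. We assume throughout:

> **(H)** The flow is dynamically convex and has finitely many prime closed orbits.

Wang, Hu and Long [WHL] conjectured, for convex $\Sigma$, that all closed orbits are then irrationally elliptic. The contact Hofer–Zehnder conjecture predicts exactly $n$ prime orbits.

### Best previous results

- Çineli, Ginzburg and Gürel [CGG1] proved that there are at least $n$ prime orbits, and exactly $n$ in the non-degenerate centrally symmetric case. For non-degenerate flows with exactly $n$ prime orbits, they proved irrational ellipticity under a non-resonance condition. That condition fails for some irrational ellipsoids.
- Li, Liu and Wang [LLW], extending [Wa], found two irrationally elliptic orbits when there are exactly $n$ prime orbits. Theorem D of [CGG2] gives two under (H) alone.
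- A non-degenerate flow in $\mathbb R^6$ has exactly three prime orbits [CGG2]. They are elliptic, by Liu–Ou [LO] and Duan–Qi [DQ]. Only two were known to be irrationally elliptic, and [DQ] notes that the usual index jump argument need not detect a third.
- A non-degenerate flow with $n\ge3$ has at most $2n-3$ prime orbits [CGG2]. For $n=4$ this leaves four or five, and [CGG2] constructs formal index data with five.

### New results

The argument of [CGG1] singles out $n$ prime orbits, which we call *essential* (see §2). If there are exactly $n$ prime orbits, as in [LLW], all of them are essential.

**Theorem 1.** *Assume (H), and let $T_1,\dots,T_n$ be the periods of the essential orbits.*

*(a) The number of irrationally elliptic essential orbits is at least $\dim_{\mathbb Q}\operatorname{span}_{\mathbb Q}(1/T_1,\dots,1/T_n)$. This dimension is at least two.*

*(b) If $n\ge4$, there are four essential orbits with the following properties. Two are irrationally elliptic. Each of the other two has at most one pair of multipliers off the unit circle, and is elliptic if none of its multipliers is a root of unity.*

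*In particular, a non-degenerate flow with $n\geq 4$ has at least four elliptic prime orbits.*

**Theorem 2.** *Assume (H) and $n=3$. Then all three essential orbits are elliptic. Two are irrationally elliptic, and so is the third unless all its multipliers are roots of unity. If the flow is non-degenerate, every closed orbit is irrationally elliptic.*

**Theorem 3.** *Assume (H), $n=4$, and that the flow is non-degenerate. Then there are exactly four prime closed orbits, and all are elliptic.*

Thus, for non-degenerate dynamically convex flows, the Wang–Hu–Long conjecture holds in $\mathbb R^6$ and the Hofer–Zehnder conjecture holds in $\mathbb R^8$. We do not exclude the degenerate alternatives in Theorems 1(b) and 2. Nor do we obtain a third irrationally elliptic orbit from (H) alone.

### Method

Suitable iterates of the essential orbits have periods that are polynomially close to each other. We show that certain types of orbit cannot lie in the interior of such a cluster, because they repel their neighbor in the action spectrum on one side.

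This builds on the crossing energy theorems of [GG2, CGGM1], which concern isolated invariant sets. The additional ingredients are monotone comparison with a local model and an estimate in the elliptic directions.

## 2. Background and clusters

### 2.1. Quoted results

Put $m=n-1$. Write $T(y)$ and $\hat\mu(y)$ for the period and mean index of a closed orbit $y$. Call $y$ *$\mathbb F$-visible* if its local symplectic homology $SH(y;\mathbb F)$ is nonzero. Let $N$ be twice the least common multiple of the orders of the roots of unity that occur as multipliers of prime orbits. The following hold under (H).

**(F1)** [CGG1, Theorem C, Corollary D]. For every field $\mathbb F$, the $\mathbb F$-visible orbits have distinct periods. The bars of the persistence module $SH^t(W;\mathbb F)$ are the intervals into which these periods cut $(0,\infty)$.

For visible $y$, let $\delta_+(y)$ be the length of the bar beginning at $T(y)$, and $\delta_-(y)$ the length of the bar ending there.

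**(F2)** [CGG1, Corollary D, Theorem E]. For $\mathbb Q$-visible $y$, the support of $SH(y;\mathbb Q)$ consists of two degrees, $\deg y$ and $\deg y+1$. The $j$-th such orbit in order of period has degree $n-1+2j$. All of them have the same ratio $\hat\mu/T$.

**(F3)** [CGG1, Lemma 2.8, §4.1.1]; see also [LLW, §5.1]. For prime $x$, either all the iterates $x^k$, $k\in N\mathbb N$, are $\mathbb Q$-visible or none is. In the first case we call $x$ *essential*. There are at least $n$ essential orbits.

Let $x$ be prime, with return map $\phi$ and $A=D\phi(0)$. Suppose it has $2h$ multipliers off the unit circle, $2g$ that are roots of unity, and $2e$ others. Thus $h+g+e=m$.

Let $\exp(2\pi i\vartheta_j)$, $1\le j\le e$, be the Krein-positive multipliers of the last kind. We normalize so that $z\mapsto e^{2\pi i\vartheta}z$ has rotation number $\vartheta$. If no two $\vartheta_j$ have integer sum, these multipliers are Krein-definite. The corresponding part of $A$ is then the direct sum of the rotations by $2\pi\vartheta_j$.

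Writing $\{\cdot\}$ for the fractional part, set
$$\psi(t)=1-2\{t\},\qquad \mu_0(k)=k\hat\mu(x)+\sum_{j=1}^e\psi(k\vartheta_j).\tag{2.1}$$
If $g=0$, then $\mu_0(k)$ is the Conley–Zehnder index $\mu(x^k)$. In general, for $k\in N\mathbb N$, it is the index of the non-degenerate part of $x^k$, and $k\hat\mu(x)\equiv2\sum_j k\vartheta_j \pmod 2$.

**(F4)** [GG1, Gi, Fe, CGG1], as assembled in [LLW, §§2.2, 4]. There is a function germ $F$ on $\mathbb R^{2g}$ with an isolated critical point such that, over $\mathbb Q$ and for all $k\in N\mathbb N$,
$$HF_{\mu_0(k)-g+j}(\phi^k)\cong HM_j(F),\qquad \dim SH_j(x^k)\le\dim HF_j(\phi^k)+\dim HF_{j-1}(\phi^k).$$
Here $HF$ and $HM$ are local Floer and local Morse homology.

For essential $x$, put $\gamma(k)=\deg x^k-\mu_0(k)$. By (F2) and (F4), $|\gamma(k)|\le g$. If $HM(F)$ is concentrated in one degree $j$, then $\gamma(k)=j-g$ for all $k$. If $HM_0(F)$ or $HM_{2g}(F)$ is nonzero, then $F$ has a strict extremum, so its homology is concentrated in that degree. Therefore:
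$$\text{if $g\le1$, or if $\gamma(k)=\pm g$ for some $k$, then $\gamma$ is constant.}\tag{2.2}$$

### 2.2. Clusters

The following is a version of the common index jump construction [LZ]. The use of a reversed cluster together with (2.2) follows [Wa, LLW, CGG2].

Put $\nu_x=1/T(x)$. Let $\Lambda\subset\mathbb R$ be the group generated by the numbers $\nu_x/N$ and $\vartheta_j(x)\nu_x$, over all prime $x$. Fix a basis $b_1,\dots,b_D$ of $\Lambda$.

For $t>0$, let $\ell_t:\Lambda\to\mathbb R$ be the homomorphism sending $b_i$ to $tb_i$ minus its nearest integer. Put $\varepsilon(t)=\max_i|\ell_t(b_i)|$. For large $t$, the number $k=k_x=t\nu_x-\ell_t(\nu_x)$ lies in $N\mathbb N$, and
$$T(x^k)=t-\frac{\ell_t(\nu_x)}{\nu_x},\qquad k\vartheta_j\equiv\ell_t(\vartheta_j\nu_x)-\vartheta_j\ell_t(\nu_x)\pmod 1.\tag{2.3}$$

When $t$ is large and $\varepsilon(t)$ is small, we call the collection of orbits $x^{k_x}$ a *cluster*. Each $\psi(k\vartheta_j)$ is then close to $1$ or to $-1$. Let $e_+$ and $e_-$ count the two cases. The *position* of an essential orbit is its place among the essential members of the cluster, ordered by period.

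**Lemma 2.1.** *There are exactly $n$ essential orbits. In any cluster, the orbit in position $i$ satisfies*
$$2e_++h+g+\gamma=2(i-1),\qquad 2e_-+h+g-\gamma=2(n-i).\tag{2.4}$$
*If $g\le1$ or $\gamma=\pm g$, then $\gamma=0$. The orbits in positions $1$ and $n$ are irrationally elliptic.*

*Proof.* By (F2) and (2.3), the mean indices of the essential members are all close to one even integer $d$. Their degrees are therefore
$$d+e_+-e_-+\gamma\in[d-m,d+m].$$
These degrees are distinct and have the parity of $m$. So there are at most $n$ essential orbits, hence exactly $n$ by (F3). Position $i$ has degree $d-m+2(i-1)$, which gives (2.4).

By Kronecker's theorem there are large $t'$ with $\ell_{t'}$ arbitrarily close to $-\ell_t$. By (2.3), the new cluster reverses the positions and interchanges $e_+$ and $e_-$. By (2.4) it changes the sign of $\gamma$. The second assertion now follows from (2.2).

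In position $1$, (2.4) gives $e_+=h=0$ and $\gamma=-g$. Hence $g=0$. Every $k\vartheta_j$ lies slightly below an integer, so no two $\vartheta_j$ have integer sum. The orbit is thus irrationally elliptic. Position $n$ is symmetric. ∎

**Proof of Theorem 1(a).** By (F1), the essential periods are pairwise incommensurable. So the dimension $r$ in the statement is at least two.

The points $P_x=\nu_x\otimes\nu_x^{-1}\in\Lambda\otimes_{\mathbb Z}\mathbb R$, for essential $x$, are distinct and span a space of dimension $r$. Their convex hull therefore has at least $r$ vertices. For each vertex choose a linear functional that is maximal only there. By Kronecker's theorem, $\ell_t$ can approximate a small positive multiple of it. By (2.3), the corresponding orbit then has position $1$, and Lemma 2.1 applies. ∎

Dirichlet's theorem gives a sequence $t\to\infty$ with $\varepsilon(t)\le t^{-1/D}$. Pass to a subsequence on which all positions and all the numbers $e_\pm,\gamma$ are constant. We call these the *fast clusters*. By (F1) and (2.3), any visible member $x^k$ whose period lies strictly between those in positions $1$ and $n$ satisfies
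$$\delta_+(x^k)+\delta_-(x^k)=O(k^{-1/D}).\tag{2.5}$$

## 3. A one-sided gap estimate

Our convention is $\iota_{X_K}\omega=-dK$. On $\mathbb C^m$, with the standard form $\omega_0$ and primitive $\lambda_0=\frac12\omega_0(w,dw)$, this means $X_K=i\nabla K$.

Let $x$ be prime, of period $T_0$. By [HM, Lemma 5.2] there are coordinates $(\theta,w)\in\mathbb R/\mathbb Z\times\mathbb C^m$ near $x$ in which
$$\alpha=\lambda_0+(T_0-K(\theta,w))\,d\theta,\qquad K=O(|w|^2).\tag{3.1}$$
The return map is the time-one map of $K$.

Any periodic $K=O(|w|^2)$ with a symplectically conjugate time-one map may be used in (3.1). Indeed, the conjugacy extends along the flows to a diffeomorphism identifying the forms $d\alpha$. The contact forms then differ by $df$ with $f|_x=0$, and Moser's argument removes this difference.

**Definition.** Fix a sign $\pm$. A *$\pm$-model of order $M$* for $x$ consists of coordinates (3.1), a splitting $w=(z,v)\in\mathbb C^l\times\mathbb C^{m-l}$ with $l\ge0$, and a function
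$$K^\pm=\sum_{j=1}^l\bigl(\pi\vartheta_j|z_j|^2\pm|z_j|^{2M+2}\bigr)+L(\theta,v),\qquad \vartheta_j\notin\mathbb Q,\quad L=O(|v|^2),$$
with the following properties.

1. Some neighborhood of $v=0$ contains no nonzero complete trajectory of $L$.
2. $\pm(K^\pm-K)\ge0$ near $w=0$.
3. For each $q\in\mathbb N$, the origin is an isolated fixed point of the time-$q$ map of $(1-\tau)K+\tau K^\pm$, uniformly in $\tau\in[0,1]$.

**Proposition 3.1.** *Let $0<\beta<1$, and suppose $x$ has a $\pm$-model of order $M>4/\beta$. Fix a field. Then*
$$\delta_\pm(x^q)\ge q^{-\beta}$$
*for all sufficiently large $q$ such that $x^q$ is visible and $\pm\psi(q\vartheta_j)>0$ for $j=1,\dots,l$.*

The rest of this section is the proof. Constants $C$ are independent of $q$.

### 3.1. The Hamiltonians

Write $\mathbb R^{2n}\setminus0=(0,\infty)\times\Sigma$, with Liouville form $\lambda=r\alpha$ and Liouville field $Z$. Let $H=\Theta(r)$, where $\Theta$ vanishes on $[0,1]$, has $\Theta''>0$ on $(1,4)$, and is affine with generic slope on $[4,\infty)$. We also require
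$$\Theta'(r)=1+\log(r/2)\quad\text{on }[3/2,3].$$

We use loops of period $T=qT_0$, with action $\int\lambda-\int H\,dt$. Put $a(r)=r\Theta'(r)-\Theta(r)$. The orbit $x^q$ gives a circle $S$ of $T$-periodic orbits of $H$ at $r=2$, with action $c=Ta(2)$.

By [CGGM2, §3], for $1<r<4$ there are isomorphisms
$$HF^{Ta(r)}(H)\cong SH^{T\Theta'(r)}(W)\tag{3.2}$$
compatible with the persistence maps. Since $a'=r\Theta''$, they multiply the lengths of short bars adjacent to $T$ by at most $3$.

Near $x$ there are ambient coordinates $(p,\theta,w)$ with $\lambda=\lambda_0+p\,d\theta$ and $W=\{p\le T_0-K\}$. Replace $K$ by
$$K+\tau\chi(w/\epsilon)(K^\pm-K),$$
where $\chi$ is a cutoff equal to $1$ near $0$. This change tends to zero in $C^1$ as $\epsilon\to0$. It defines star-shaped hypersurfaces $\Sigma_\tau$, with radial coordinates $r_\tau$. Put
$$H_\tau=H+\chi_1(r)\bigl(\Theta(r_\tau)-H\bigr),\qquad H'=H_1,$$
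where $\chi_1$ is a cutoff supported in $(1,4)$ and equal to $1$ on $[3/2,3]$.

Then $\pm H_\tau$ is nondecreasing in $\tau$. The circle $S$ is a uniformly isolated set of orbits of $H_\tau$, always of action $c$. We fix $\epsilon$ small, independently of $q$.

Let $\rho=\log(r_1/2)$. On the invariant shell $Y=\{|\rho|\le1/5\}$, the field $X_{H'}$ is $1+\rho$ times the Reeb field of $\alpha'=\lambda|_{\Sigma_1}$.

The action of an orbit is $\int(dH'(Z)-H')\,dt$, and this integrand is uniformly close to $a(r)$. Hence, for large $T$,
$$\text{an orbit of $H'$ with action $c'$, $|c'-c|\le1$, lies in $Y$ and has }|\rho|\le C|c'-c|/T.\tag{3.3}$$

Near $x\subset\Sigma_1$, the form $Dw=dw-X_{K^\pm}d\theta$ annihilates the Reeb field and identifies $\ker\alpha'$ symplectically with $\mathbb C^m$. Fix a time-independent compatible almost complex structure $J$ that is cylindrical for $\Sigma_1$ on $Y$ and for $\Sigma$ on $\{r\ge4\}$. Near $x$, let it correspond to $i$ under $Dw$.

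### 3.2. Cylinders of small energy

Consider bounded solutions $u:\mathbb R\times\mathbb R/T\mathbb Z\to\mathbb R^{2n}$ of
$$u_s+J(u_t-X_{H'})=0,$$
with energy $E=\iint|u_s|^2$. The action increases with $s$.

**Lemma 3.2.** *For large $q$ as in Proposition 3.1, every solution with $E\le5q^{-\beta}$ that approaches $S$ as $s\to\mp\infty$ is independent of $s$.*

*Proof.* The maximum principle confines $u$ to a fixed compact set. The standard small-energy estimate (see [Sa, §1.5]) gives
$$|u_s|\le CE^{1/4}.\tag{3.4}$$

*Step 1: $u$ stays in $Y$.* This is a variant of the location constraint in [CGGM1]. By (3.3), it holds for $s\ll0$. While it holds, write $u=(\rho,y)$ with $y\in\Sigma_1$. Let $\Pi$ be the projection to $\ker\alpha'$ along the Reeb field. The Floer equation reads
$$\alpha'(y_t)=1+\rho+\rho_s,\qquad \alpha'(y_s)=-\rho_t,\qquad \Pi y_s+J\Pi y_t=0.$$
Evaluating $y^*d\alpha'$ gives $\Delta\rho+\rho_s=|\Pi y_s|^2$. Hence $G(s)=\int\rho^2dt$ satisfies
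$$\tfrac12(G''+G')=\int\bigl(|\nabla\rho|^2+\rho|\Pi y_s|^2\bigr)dt\le\int|u_s|^2dt.$$

As $s\to-\infty$ we have $G'\to0$ and, by (3.3), $\limsup G\le CE$. Integrating gives $G'+G\le CE$, and so $G\le CE$. Since $|\rho_t|\le1$, it follows that $|\rho|\le CE^{1/3}$. Thus $u$ never reaches $\partial Y$.

We now treat the sign $+$. Fix a small $b>0$ as in property 1 of the model, and put $R=T^{-\beta/8}$. Let $s_0$ be the first value of $s$ at which the loop $u(s,\cdot)$ reaches the boundary of
$$\{|v|<b,\ |z_j|<R\text{ for all }j\}.$$
Suppose $s_0<\infty$. For $s\le s_0$, lift $\theta\circ u$ to a real function with $\theta(s,t+T)=\theta(s,t)+q$. The Floer equation and (3.4) give
$$D_sw+iD_tw=0,\qquad |D_sw|=|D_tw|\le|u_s|,\qquad |d\theta|\le C,\qquad \theta_t\ge1/C.\tag{3.5}$$

*Step 2: $|v|$ cannot reach $b$.* Parametrize $v(s_0,\cdot)$ by $\theta$. By (3.4) and (3.5), it solves Hamilton's equation for $L$ with error $O(E^{1/4})$.

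Suppose it reached $|v|=b$ for arbitrarily large $q$. After integer shifts of $\theta$, Arzelà–Ascoli would give a complete trajectory in $\{|v|\le b\}$ touching the boundary. This contradicts property 1.

*Step 3: $|z_j|$ cannot reach $R$.* Drop the index $j$ and put $\zeta=e^{-2\pi i\vartheta\theta}z$. Then
$$d\zeta=e^{-2\pi i\vartheta\theta}Dz+i(2M+2)|z|^{2M}\zeta\,d\theta.$$
Let $\|\cdot\|$ be the $L^2$ norm in $t\in[0,T]$, and put $\eta(s)=C\sup_t|z|^{2M}$. We obtain
$$\|\zeta_s+i\zeta_t\|\le\eta\|\zeta\|,\qquad \|d\zeta\|\le\|Dz\|+\eta\|\zeta\|.\tag{3.6}$$
Here $\eta(s)\to0$ as $s\to-\infty$. Also $T\eta\le CTR^{2M}\to0$ as $q\to\infty$, because $M>4/\beta$.

Expand
$$\zeta=T^{-1/2}\sum_\kappa\zeta_\kappa(s)e^{i\kappa t},\qquad \kappa\in\tfrac{2\pi}{T}(\mathbb Z-q\vartheta).$$
No frequency is zero. Every positive frequency is at least $\pi/T$, since $\{q\vartheta\}<1/2$.

Let $\zeta^\pm$ be the positive and negative frequency parts, and put $Q=\|\zeta^+\|^2-\|\zeta^-\|^2$. By (3.6),
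$$\tfrac12Q'\ge\sum_\kappa(|\kappa|-\eta)|\zeta_\kappa|^2.$$
For $s\ll0$ the right side is nonnegative. Since $Q(-\infty)=0$, we have $Q\ge0$ there. For all $s\le s_0$ the right side is at least $\eta Q$, because $2\eta\le\pi/T$. Therefore $Q\ge0$ for all $s\le s_0$.

Thus $\|\zeta\|^2\le2\|\zeta^+\|^2$, which gives
$$\|\zeta\|\le T\|\zeta_t\|,\qquad T^{-1}\|\zeta\|^2\le\sum_\kappa|\kappa||\zeta_\kappa|^2.$$
The first inequality and (3.6) imply $\|d\zeta\|\le2\|Dz\|$. Consequently
$$\sum_\kappa(|\kappa|+T^{-1})|\zeta_\kappa(s_0)|^2\le4\int_{-\infty}^{s_0}\|\zeta_s\|\,\|\zeta_t\|\,ds\le CE.$$

By Cauchy–Schwarz, the average of $\zeta(s_0,\cdot)$ over any unit interval has squared modulus at most
$$\frac{CE}{T}\sum_\kappa\frac{\min(1,4\kappa^{-2})}{|\kappa|+T^{-1}}\le CE\log T.$$
Moreover $|\zeta_t|\le CE^{1/4}+\eta R$. Hence
$$|z(s_0,t)|\le C\sqrt{E\log T}+CE^{1/4}+\eta R=o(R).$$
Together with Step 2, this shows that $s_0=\infty$.

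*Step 4.* Any limit orbit at $s=+\infty$ lies in the closure of the region above and winds $q$ times around $x$. It has $v=0$ by property 1. It has $z_j=0$ because
$$q\vartheta_j+q(M+1)|z_j|^{2M}/\pi\notin\mathbb Z\qquad\text{for }|z_j|\le R.$$
So it belongs to $S$, and $E=0$.

For the sign $-$, run Steps 2–4 from $s=+\infty$, replacing $\zeta(s,t)$ by $\overline{\zeta(-s,t)}$. This preserves (3.6) and replaces $\vartheta$ by $-\vartheta$. ∎

### 3.3. Proof of Proposition 3.1

Fix a large $q$. Choose $\sigma\in(3q^{-\beta},4q^{-\beta})$ and then a much smaller $\sigma'>0$, so that the endpoints below avoid the action spectra of $H$ and $H'$. By (F1),
$$HF^{(c-\sigma',c+\sigma')}(H)=HF(H,S),$$
the local Floer homology of $S$.

Let $\mathcal U$ be a small neighborhood of $S$ in the loop space whose closure contains no other orbit of any $H_\tau$. We compute Floer homology using sufficiently small regular perturbations of the data.

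Take the sign $+$. Every Floer cylinder for the perturbed $H'$ with actions in $(c-\sigma',c+\sigma)$ and lower end in $\mathcal U$ stays in $\mathcal U$. Otherwise, translate the first exit to $s=0$ and let the perturbation tend to zero. The limit contradicts Lemma 3.2.

Hence projection onto the generators in $\mathcal U$ is a chain map to the local complex. Since $H\le H'$, we get a composition
$$HF(H,S)\to HF^{(c-\sigma',c+\sigma)}(H)\to HF^{(c-\sigma',c+\sigma)}(H')\to HF(H',S).$$

It counts continuation cylinders with both ends near $S$. The homotopy is monotone and both end actions tend to $c$ with the perturbation, so their energies tend to zero. By compactness and uniform isolation, they stay in $\mathcal U$.

The composition is therefore the local continuation map. Subdividing the $\tau$-interval factors it into the isomorphisms that give homotopy invariance of local Floer homology [Gi, §3.2].

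So the first arrow is injective. The bar of $H$ beginning at $c$ therefore has length at least $\sigma$, and (3.2) gives $\delta_+(x^q)\ge q^{-\beta}$.

For the sign $-$, Lemma 3.2 shows instead that the generators in $\mathcal U$ span a subcomplex. Since $H'\le H$, the same argument shows that the composition
$$HF(H',S)\to HF^{(c-\sigma,c+\sigma')}(H')\to HF^{(c-\sigma,c+\sigma')}(H)\to HF(H,S)$$
is an isomorphism. The last arrow is onto, so the bar ending at $c$ has length at least $\sigma$. ∎

## 4. Orbits that cannot lie inside a fast cluster

**Proposition 4.1.** *Let $x$ be prime. Suppose that, over some field and along a sequence $q\to\infty$, the orbit $x^q$ is visible and $\delta_+(x^q)+\delta_-(x^q)=O(q^{-1/D})$. Then none of the following holds.*

*(i) $g=0$, and either $\psi(q\vartheta_j)\to1$ for all $j$, or $\psi(q\vartheta_j)\to-1$ for all $j$. This includes the case $g=e=0$.*

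*(ii) $n=3$, $g=h=0$, and $A$ is not semisimple.*

*(iii) $n=3$, $g=h=1$, and $HM(F)$ is nonzero and concentrated in degree one.*

In each case we construct a model to which Proposition 3.1 applies. Taking $\beta<1/D$ then gives a contradiction.

### 4.1. Case (i)

No two $\vartheta_j$ have integer sum. So we may choose $K$ with quadratic part
$$K_2=\pi\sum_{j=1}^e\vartheta_j|z_j|^2+Q_\theta(v),$$
where the time-one map of $Q_\theta$ is hyperbolic. We claim that for every $k$ one can arrange
$$K=K_2+O(|w||v|^2)+O(|w|^k).\tag{4.1}$$

Given the claim, take $k=2M+3$. For small $\epsilon>0$,
$$K^\pm=K_2\pm\sum_j|z_j|^{2M+2}\pm\epsilon|v|^2$$
is a $\pm$-model of order $M$. Property 3 holds because all iterates of the interpolating linear maps are non-degenerate. We apply Proposition 3.1 with the sign of $\lim\psi(q\vartheta_j)$.

We prove (4.1) by induction. It holds for $k=3$. Assume it for $k$, and let $R_\theta$ be the part of $K$ that has degree $k$ and is at most linear in $v$. Let $\Phi_\theta$ be the flow of $K_2$.

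A periodic change of variables generated by a polynomial $\chi_\theta$ of the same type changes $R_\theta$, up to sign, by $\partial_\theta\chi+d\chi(X_{K_2})$. Otherwise it changes only terms of higher degree. The range of this operator consists of those $R_\theta$ with
$$\int_0^1R_\theta\circ\Phi_\theta\,d\theta\in\operatorname{im}(A^*-1).$$

On polynomials linear in $v$, the map $A^*-1$ is invertible, by hyperbolicity. On polynomials in $z$, the map $A^*$ is semisimple. So we can arrange $R_\theta=P\circ\Phi_\theta^{-1}$, where $P(z)$ is $A$-invariant and homogeneous of degree $k$.

It remains to show that $P=0$. This is an argument of Birkhoff–Lewis type (compare [Mo]). Suppose $P\ne0$.

A center manifold of $\phi$, of high finite smoothness, is a graph $v=O(|z|^k)$. Its symplectic form is $\omega_0+O(|z|^{2k-2})$. In a Darboux chart, the restriction of $\phi$ is a symplectic germ
$$f(z)=U\bigl(z+X_P(z)\bigr)+O(|z|^k),\qquad U=\operatorname{diag}(e^{2\pi i\vartheta_j}).$$

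Let $\mathcal T$ be the closure of the powers of $U$. Along our sequence $U^q\to1$, so the small logarithm of $U^q$ eventually lies in the Lie algebra of $\mathcal T$. Its angles all have the same strict sign. Thus $\mathcal T$ contains the Hamiltonian flow of a positive definite quadratic form $I$. This flow preserves $P$.

Choose $\iota=\pm1$ so that $\iota P$ takes a positive value, and put $G=I-\iota P$. For $f_\epsilon(z)=\epsilon^{-1}f(\epsilon z)$ we have, in $C^1$ on balls and uniformly in $j$,
$$U^{-j-1}f_\epsilon U^j=\mathrm{id}+\epsilon^{k-2}X_P+O(\epsilon^{k-1}).$$

Fix a large ball and a small $s>0$. Let $j\to\infty$ with $U^j\to\exp(-\iota sX_I)$, and define $\epsilon$ by $j\epsilon^{k-2}=s$. Convergence of Euler's scheme gives
$$f_\epsilon^j\to\exp(-\iota sX_G)\quad\text{in }C^1.$$
Now let $s\to0$, choosing $j$ so large that the error is at most $s^2$. The generating functions of these maps, divided by $-\iota s$, converge to $G$ in $C^2$ up to constants.

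Every function $C^2$-close to $G$ has a critical point away from $0$. To see this, write $z=\varrho\xi$ with $I(\xi)=1$, and let $P_*=\max\iota P(\xi)$. On the compact set $\{\iota P(\xi)\ge P_*/2\}$, the function $\varrho^2-\varrho^k\iota P(\xi)$ has a non-degenerate maximum in $\varrho>0$. Its value is a positive constant times $(\iota P(\xi))^{-2/(k-2)}$. These radial maxima persist under perturbation. The least of their values is still attained where $\iota P(\xi)>P_*/2$, and this gives a critical point.

Hence $f$ has nonzero periodic orbits in every neighborhood of $0$, contradicting (H). So $P=0$, which completes the induction. ∎

### 4.2. Case (ii)

Write $w=\xi+i\eta$ with $\xi,\eta\in\mathbb R^2$. By the normal form for a non-semisimple double pair of unit multipliers [Wi], we may choose $K$ with quadratic part
$$K_2=2\pi\vartheta(\xi_1\eta_2-\xi_2\eta_1)\mp|\eta|^2,\qquad\vartheta\notin\mathbb Q,$$
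for one of the two signs. Put $K^\pm=K_2\pm\frac12|w|^2$. Then $\pm(K^\pm-K)\ge0$ near $0$.

The quadratic part of $(1-\tau)K+\tau K^\pm$ is
$$2\pi\vartheta(\xi_1\eta_2-\xi_2\eta_1)\mp\bigl((1-\tfrac\tau2)|\eta|^2-\tfrac\tau2|\xi|^2\bigr).$$
The two summands Poisson commute, so this is hyperbolic for $0<\tau\le1$. For $\tau=0$, all its iterates are non-degenerate. Thus $K^\pm$ is a model with $l=0$. ∎

### 4.3. Case (iii)

Let $f$ be the restriction of $\phi^N$ to a two-dimensional center manifold. The fixed point index of $\phi^N$ is the index of $f$ times that of the hyperbolic part. Taking Euler characteristics in (F4) shows that $f$ has index $-\dim HM_1(F)<0$.

Every complete orbit of $\phi^N$ near $0$ lies in the center manifold. The next lemma therefore shows that $K$ itself is a model, with $l=0$. (For analytic maps, compare Simó's instability criterion [Si].)

**Lemma 4.2.** *Let $f$ be an area-preserving $C^3$ germ of $(\mathbb R^2,0)$ with $Df(0)$ unipotent. If $0$ is an isolated fixed point of index different from $1$, then some neighborhood of $0$ contains no other complete orbit.*

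*Proof.* After a linear change of coordinates, $b=f-\mathrm{id}$ has $C^3$ norm at most $\epsilon$ on the unit disc and vanishes only at $0$. Here $\epsilon$ is a small absolute constant, and all implied constants below are absolute. Put $d=|b|$.

Let $dS=f^*\lambda_0-\lambda_0$ with $S(0)=0$, and define
$$V(w)=\int_{[w,f(w)]}\lambda_0-S(w).$$
Differentiation gives $dV=-\omega_0\bigl(b,\frac12(dw+df)\bigr)$. Hence $X_V=b+O(\epsilon d)$. The only critical point of $V$ is $0$. By the index assumption, $V$ has no local extremum.

*Step 1: an approximate first integral.* Let $\mathbf m(\xi)\in\mathbb R^6$ list the monomials of degree at most two. Taylor's formula gives matrices $B_w=1+O(\epsilon)$ with
$$\mathbf m(f(w+\xi)-w)=B_w\mathbf m(\xi)+O(|\xi|^3).$$
Let $c_w(t)-w$ consist of the two degree-one entries of $B_w^t\mathbf m(0)$. Then
$$c_w(0)=w,\qquad c_w(1)=f(w),\qquad \dot c_w=b(w)+O(\epsilon d)\ \text{ on }[0,1].$$
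Also $c_w(j)=f^j(w)+O(d^3)$ for integers $0\le j\le42$.

Let $f_w$ be the quadratic Taylor polynomial of $f$ at $w$. Each component of
$$f_w(c_w(t))-c_{f(w)}(t)$$
is a matrix coefficient of $(B_w^t\otimes B_w^t)\oplus B_{f(w)}^t$. So it solves a constant-coefficient linear differential equation of order $42$ whose characteristic roots are $O(\epsilon)$. It is $O(d^3)$ at $t=0,\dots,41$.

These values bound a solution on $[0,1]$, up to an absolute constant. For $\epsilon=0$ this is polynomial interpolation, and it persists for small $\epsilon$ by continuity. Therefore $f\circ c_w-c_{f(w)}=O(d^3)$ on $[0,1]$.

Put $\widetilde V(w)=\int_{c_w|[0,1]}\lambda_0-S(w)$. Estimating the areas between the arcs gives
$$\widetilde V-V=O(\epsilon d^2),\qquad \widetilde V(f(w))-\widetilde V(w)=\int_{c_{f(w)}}\lambda_0-\int_{f\circ c_w}\lambda_0=O(d^4).\tag{4.2}$$

*Step 2: no close returns.* There is no closed polygon, avoiding $0$, whose direction always makes an acute angle with $X_V$. Such a polygon would contain a simple closed one. Along it, $\nabla V$ would point always inward or always outward, and $V$ would have an interior extremum.

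Suppose $(w_i)_{i\in\mathbb Z}$ is a nonzero orbit in the disc of radius $\epsilon$. Put $d_i=d(w_i)$ and join consecutive points by segments. These edges are almost parallel to $X_V$.

The disc of radius $d_i/10$ about $w_i$ meets only the two edges adjacent to $w_i$. If it contained a point $p$ of a later edge, then $w_{i+1}\to\cdots\to p\to w_{i+1}$ would be a forbidden polygon. For an earlier edge, use $p\to\cdots\to w_{i-1}\to p$.

The discs of radii $d_i/20$ are therefore disjoint, and $\sum d_i^2=O(\epsilon^2)$. In particular $w_i\to0$ as $i\to\pm\infty$. The edges, together with $0$, form a closed curve $\Gamma$.

*Step 3.* Assume $d_0=\max d_i$. Then $\sum d_i^4=O(\epsilon^2d_0^2)$, so (4.2) gives $V=O(\epsilon d_0^2)$ on $\Gamma$.

At the two points $w_0\pm\frac1{20}\nabla V(w_0)$ we have $|V|\ge d_0^2/40$. The segment between them crosses $\Gamma$ exactly once. So their winding numbers differ, and one of them lies in a bounded component of $\mathbb R^2\setminus\Gamma$. Then $V$ has an extremum in that component, a contradiction. ∎

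This completes the proof of Proposition 4.1.

## 5. Proofs of Theorems 1(b) and 2

Let $n\ge3$ and use the fast clusters. The orbits in positions $1$ and $n$ are irrationally elliptic, by Lemma 2.1.

For the orbit in position $2$, (2.4) reads
$$2e_++h+(g+\gamma)=2,\tag{5.1}$$
and all three terms are nonnegative. By (2.5), Proposition 4.1 applies to this orbit.

If $h=2$, then $e_+=0$ and $\gamma=-g$. Lemma 2.1 gives $g=0$, which contradicts Proposition 4.1(i). Hence $h\le1$. If moreover $g=0$, then (5.1) shows that $h$ is even, so $h=0$.

The same argument applies in position $n-1$, with $e_-$ in place of $e_+$. For $n\ge4$, the positions $1,2,n-1,n$ are distinct. This proves Theorem 1(b). ∎

Now let $n=3$ and consider the middle orbit. If $g=2$, all its multipliers are roots of unity, and it is elliptic.

Otherwise $\gamma=0$ by Lemma 2.1, so $h+g$ is even by (5.1). If $h=g=1$, then $\gamma=0$ means that $HM(F)$ is concentrated in degree one. Proposition 4.1(iii) excludes this case.

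Thus $h=g=0$. By Proposition 4.1(ii), $A$ is semisimple, so the orbit is irrationally elliptic. Finally, a non-degenerate flow has no further prime orbits, by [CGG2, Corollary B]. This proves Theorem 2. ∎

## 6. Proof of Theorem 3

Let $n=4$ and let the flow be non-degenerate. The four essential orbits $x_1,\dots,x_4$ are elliptic by Theorem 1. We must exclude any other prime orbit.

A prime orbit is *alternating* if the parity of the index of its iterates alternates. Its even iterates are *bad*, and all other orbits are *good*. Every orbit is $\mathbb F_2$-visible, and the $\mathbb Q$-visible ones are the good ones. So the non-essential prime orbits are exactly the alternating ones.

We use the following facts from [CGG2, Theorem A and §2.2].

- There is at most one alternating prime orbit.
- All closed orbits have the same ratio $\hat\mu/T$.
- Distinct prime orbits have incommensurable periods.
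- The index is a nondecreasing function of the period.

Suppose an alternating prime orbit $y$ exists. Put $\nu_i=1/T(x_i)$ and $2\eta=1/T(y)$.

### 6.1. The dynamical constraint

In a fast cluster the essential members have indices $d\pm1$ and $d\pm3$. The member $y^k$ is bad, so its index $d+e_+-e_-$ is even. It thus lies strictly between $d-3$ and $d+3$, and (2.5) holds over $\mathbb F_2$.

Proposition 4.1(i) gives $e_\pm\ge1$. Since $e_++e_-$ is even and at most $3$, we get $e_+=e_-=1$. So $y^k$ has index $d$ and lies between positions $2$ and $3$.

By (2.3), the $\mathbb Q$-linear functional $\varphi(\nu)=\nu\,\ell_t(\eta)/\eta-\ell_t(\nu)$ satisfies, after relabeling,
$$\varphi(\nu_1),\varphi(\nu_2)<0=\varphi(\eta)<\varphi(\nu_3),\varphi(\nu_4).\tag{6.1}$$

### 6.2. The index constraints

The next lemma is a form of the frequency matching used in [GG3, CGG2].

**Lemma 6.1.** *Let $(\vartheta_l)$ and $(\beta_j)$ be finite lists of irrational numbers, the second longer than the first. If $\sum_j\psi(k\beta_j)-\sum_l\psi(k\vartheta_l)$ is an affine function of $k\in\mathbb N$, then two of the $\beta_j$ have integer sum.*

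*Proof.* The function is bounded, hence constant. Using that $\psi$ is odd, write it as $\sum c_\theta\psi(k\theta)$, over classes $\theta\in\mathbb R/\mathbb Z$ that are distinct up to sign. If the conclusion fails, some $c_\theta$ is nonzero.

Among these classes choose a $\theta$ that is not an integer multiple of another. This is possible because they are irrational. The mean over $k$ of $\psi(k\theta')e^{-2\pi ik\theta}$ vanishes unless $\theta\in\mathbb Z\theta'$, and it is nonzero for $\theta'=\theta$. So our constant function has a nonzero Fourier coefficient at $\theta$, a contradiction. ∎

The number of good orbits of period at most $t$ is
$$\mathcal N(t)=\sum_j\lfloor t\nu_j\rfloor+\lfloor2t\eta\rfloor-\lfloor t\eta\rfloor.$$
A good orbit of period $t$ has index $3+2\mathcal N(t)$. By monotonicity and parity, a bad one has index $4+2\mathcal N(t)$. In particular, for all $k$,
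$$\mu(y^k)=4+k+2\sum_j\lfloor k\nu_j/2\eta\rfloor.$$

Compare these formulas with (2.1), using $2\lfloor t\rfloor=2t-1+\psi(t)$ and $e\le3$. For $y$, apply Lemma 6.1 to the four numbers $\nu_j/2\eta$. For $x_i$, apply it to the five numbers $\nu_j/\nu_i$ ($j\ne i$), $2\eta/\nu_i$ and $-\eta/\nu_i$. We obtain:

- **(R$_0$)** $\nu_a+\nu_b\in2\eta\mathbb Z$ for some $a<b$.
- **(R$_i$)**, $1\le i\le4$: $\mathbb Z\nu_i$ contains a number of the form $\eta-\nu_j$, $\nu_j+2\eta$ or $\nu_j+\nu_l$, with $i,j,l$ distinct.

By (6.1), $a\le2<b$. We show that these relations are incompatible with (6.1).

### 6.3. Reduction to a rational plane

The rational span $P$ of $\eta,\nu_a,\nu_b$ is a plane. Let $\nu_{a'},\nu_{b'}$ be the other two frequencies, and suppose one of them lies outside $P$.

Each relation involves three pairwise independent numbers, with nonzero coefficients. So both $\nu_{a'}$ and $\nu_{b'}$ lie outside $P$, and a relation involving one involves the other. Its third number spans the line $P\cap\operatorname{span}_{\mathbb Q}(\nu_{a'},\nu_{b'})$, so it is always the same.

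If that number is some $\nu_j$, then (R$_{a'}$) and (R$_{b'}$) give $\nu_j=-\nu_{a'}-\nu_{b'}$, which is absurd. Hence it is $\eta$.

Then (R$_a$) and (R$_b$) involve only $\nu_a,\nu_b,\eta$. By (6.1) they say that $\eta-\nu_b\in\mathbb Z\nu_a$ and $\eta-\nu_a\in\mathbb Z\nu_b$. Thus $\eta=\nu_a+\nu_b$, contradicting (R$_0$). So all five numbers lie in $P$.

### 6.4. The planar case

Choose $\xi\in P$ with $\varphi(\xi)>0$, and write
$$\nu_i=p_i(s_i\eta-\xi)\quad(i=1,2),\qquad \nu_j=p_j(s_j\eta+\xi)\quad(j=3,4),$$
with rational coefficients and all $p_i>0$. Scale $\xi$ so that $\max p_i=1$. Label the orbits so that
$$A:=s_2-s_1>0,\qquad B:=s_3-s_4>0.$$
For $i\le2<j$ put $\sigma_{ij}=s_i+s_j$. This is positive, since $\sigma_{ij}\eta=\nu_i/p_i+\nu_j/p_j$. Note that $\sigma_{2j}=\sigma_{1j}+A$ and $\sigma_{i3}=\sigma_{i4}+B$.

Relation (R$_0$) says
$$p_a=p_b,\qquad p_a\sigma_{ab}\in2\mathbb N.\tag{6.2}$$
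Comparing coefficients shows that (R$_i$), for $i=1,2$, takes one of the following forms, where $j\in\{3,4\}$.

| Type | Index | Conditions |
|---|---|---|
| I | $i=1,2$ | $p_j\in\mathbb Np_i$ and $p_j\sigma_{ij}=1$ |
| II | $i=1$ | $p_2\in\mathbb Np_1$ and $p_2A=1$ |
| III | $i=2$ | $p_1\in\mathbb Np_2$ and $p_1A=2$ |
| IV | $i=2$ | $p_1-p_j\in\mathbb Np_2$ and $p_1A=p_j\sigma_{2j}$ |

Here $\mathbb N$ excludes zero. The forms of (R$_4$) and (R$_3$) follow by the symmetry $i\leftrightarrow5-i$, $A\leftrightarrow B$.

Some index $i$ with $p_i=1$ has a relation of type I. Otherwise, by symmetry, assume $p_1=1$ or $p_2=1$. Type IV is impossible when $p_2=1$. Types II and III then force $p_1=p_2=1$ and both $A=1$ and $A=2$.

Hence $p_i=p_j=\sigma_{ij}=1$ for some pair $i\le2<j$. Up to symmetry there are three cases.

**The pair is $(2,3)$.** Then $p_a\sigma_{ab}\le1$, contradicting (6.2).

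**The pair is $(1,3)$.** Then $\sigma_{14},B<1$ and $\sigma_{23}=1+A$. So (6.2) forces $a=2$ and $A\ge1$. Consider the type of (R$_2$).

- Type I gives $p_2\sigma_{2b}\le p_j\sigma_{2j}+B<2$.
- Type III gives $1/p_2\in\mathbb N$ and $2<\sigma_{2b}\le3$. But (6.2) then makes $\sigma_{2b}$ an even integer.
- Type IV requires $j=4$ and $p_2+p_4\le1$. So $b=4$ and $p_2=p_4\le1/2$. Then $A=p_4(\sigma_{14}+A)$ gives $A\le\sigma_{14}<1$.

Each is a contradiction.

**The pair is $(1,4)$.** If (R$_2$) had type I, then $j=3$ and $p_2\le p_3=1/\sigma_{23}$. This would give $p_a\sigma_{ab}\le1$. So either
$$A=2,\ \ 1/p_2\in\mathbb N,\qquad\text{or}\qquad A=p_3\sigma_{23},\ \ 1-p_3\in\mathbb Np_2.$$
The symmetric alternatives hold for $B$. Now examine (6.2).

- If $(a,b)=(1,4)$, then $p_a\sigma_{ab}=1$.
- If $(a,b)=(2,4)$, then $p_2=1$, so $A=2$ and $p_a\sigma_{ab}=3$. The case $(1,3)$ is symmetric.
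- If $(a,b)=(2,3)$, then $p_2=p_3$ is the reciprocal of an integer. By (6.2), the numbers $\sigma_{23}$, $A$ and $B$ are all even integers. But $\sigma_{23}=1+A+B$.

All cases are impossible. So $y$ does not exist, and Theorem 3 follows. ∎

## References

[CGG1] E. Çineli, V. Ginzburg, B. Gürel, *Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures*, arXiv:2410.13093.

[CGG2] E. Çineli, V. Ginzburg, B. Gürel, *On the Hofer–Zehnder conjecture for Reeb flows without symmetry*, arXiv:2611.17542.

[CGGM1] E. Çineli, V. Ginzburg, B. Gürel, M. Mazzucchelli, *Invariant sets and hyperbolic closed Reeb orbits*, arXiv:2309.04576.

[CGGM2] E. Çineli, V. Ginzburg, B. Gürel, M. Mazzucchelli, *On the barcode entropy of Reeb flows*, arXiv:2401.01421.

[DQ] H. Duan, Z. Qi, *Stability of closed characteristics and invariant sets on star-shaped hypersurfaces*, arXiv:2607.15546.

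[Fe] E. Fender, *Local symplectic homology of Reeb orbits*, arXiv:2010.01438.

[Gi] V. Ginzburg, *The Conley conjecture*, Ann. of Math. 172 (2010).

[GG1] V. Ginzburg, B. Gürel, *Local Floer homology and the action gap*, J. Symplectic Geom. 8 (2010).

[GG2] V. Ginzburg, B. Gürel, *Hyperbolic fixed points and periodic orbits of Hamiltonian diffeomorphisms*, Duke Math. J. 163 (2014).

[GG3] V. Ginzburg, B. Gürel, *Pseudo-rotations vs. rotations*, arXiv:1812.05782.

[HM] U. Hryniewicz, L. Macarini, *Local contact homology and applications*, J. Topol. Anal. 7 (2015).

[LLW] X. Li, H. Liu, W. Wang, *Two irrationally elliptic closed orbits of Reeb flows on the boundary of star-shaped domain in $\mathbb R^{2n}$*, arXiv:2510.06597.

[LO] L. Liu, Y. Ou, *Three elliptic closed characteristics on the non-degenerate compact convex hypersurfaces in $\mathbb R^6$*, arXiv:2603.12656.

[LZ] Y. Long, C. Zhu, *Closed characteristics on compact convex hypersurfaces in $\mathbb R^{2n}$*, Ann. of Math. 155 (2002).

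[Mo] J. Moser, *Proof of a generalized form of a fixed point theorem due to G. D. Birkhoff*, Lecture Notes in Math. 597 (1977).

[Sa] D. Salamon, *Lectures on Floer homology*, IAS/Park City Math. Ser. 7 (1999).

[Si] C. Simó, *Stability of degenerate fixed points of analytic area preserving mappings*, Astérisque 98–99 (1982).

[Wa] W. Wang, *Irrationally elliptic closed characteristics on compact convex hypersurfaces in $\mathbb R^{2n}$*, J. Funct. Anal. 282 (2022).

[WHL] W. Wang, X. Hu, Y. Long, *Resonance identity, stability, and multiplicity of closed characteristics on compact convex hypersurfaces*, Duke Math. J. 139 (2007).

[Wi] J. Williamson, *On the normal forms of linear canonical transformations in dynamics*, Amer. J. Math. 59 (1937).
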